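\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{conjecture}[proposition]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\scL}{\mathcal{L}}
\newcommand{\scA}{\mathcal{A}}
\newcommand{\scO}{\mathcal{O}}
\newcommand{\frM}{\mathfrak{M}}
\newcommand{\frp}{\mathfrak{p}}
\DeclareMathOperator{\DF}{DF}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\gr}{gr}
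\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}

\title[Compact moduli of polarised Fano manifolds]{K-semistable reduction and compact moduli of polarised Fano manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct proper moduli spaces of K-polystable varieties for Fano manifolds whose polarisation need not be anti-canonical. The construction works in all dimensions, on an explicit neighbourhood of the anti-canonical ray containing the interior of the one in Dervan's alpha invariant criterion. It compactifies the moduli of constant scalar curvature K\"ahler metrics in these classes. The main step is to show that a K-semistable family over a punctured curve has a K-semistable limit.
\end{abstract}

\maketitle

\section{Introduction}

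One of the main reasons for studying constant scalar curvature K\"ahler (cscK) metrics is that they select the polarised manifolds which have a good moduli theory. Polarised cscK manifolds form a Hausdorff moduli space \cite{FS,DN}, and the existence of a cscK metric has recently been characterised by uniform versions of K-stability \cite{BoJ,Tru}. It remains to understand how such manifolds degenerate. The expected answer is the following.

\begin{conjecture}[K-moduli conjecture, see \cite{Oda}]\label{conj}
K-semistable polarised varieties with fixed numerical invariants form an algebraic stack of finite type. This stack has a projective good moduli space, which parametrises the K-polystable varieties.
\end{conjecture}

For $L=K_X$ this is the theory of stable varieties \cite{Kol23}. For $L=-K_X$, compact moduli spaces were first constructed for smoothable varieties \cite{LWX,Oda15}, and the general result is due to many authors, the last step being \cite{LXZ}; see \cite{XuBook}.

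\begin{theorem}\label{logfano}
K-semistable log Fano pairs with fixed dimension, volume and denominators have a projective good moduli space. In particular, a K-semistable log Fano pair over the fraction field of a discrete valuation ring extends, after a finite extension, to a family of log Fano pairs with K-semistable central fibre.
\end{theorem}

In both cases the polarisation is proportional to a log canonical class, and this is what allows the minimal model program to produce limits. We consider polarisations with no such proportionality. The \emph{slope} of an $n$-dimensional polarised variety is
$$\mu(X,L)=\frac{-K_X.L^{n-1}}{L^n}.$$
Dervan \cite{Der} proved that the Mabuchi functional is coercive if $\alpha(X,L)>\frac{n}{n+1}\mu(X,L)$ and $-K_X-\frac{n}{n+1}\mu(X,L)L$ is nef. By Chen--Cheng \cite{CC} there is then a cscK metric in $c_1(L)$. We drop the hypothesis on the alpha invariant, and assume only that
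\begin{equation}\label{star}\tag{$*$}
-K_X-\frac{n}{n+1}\mu(X,L)L \quad\text{is big.}
\end{equation}
On a Fano manifold this defines an open cone of polarisations, which contains $-K_X$ and the interior of Dervan's region. Unlike nefness, \eqref{star} passes to normal degenerations.

A variety is of \emph{Fano type} if it carries a boundary making it a klt log Fano pair. A \emph{limit} of a family is the central fibre of a flat polarised family over a discrete valuation ring whose generic fibre belongs to the given family. Members of the family count as limits. Our main result is the following.

\begin{theorem}\label{main}
Consider a family of polarised Fano manifolds over an irreducible complex variety, each of which satisfies \eqref{star}. Then the K-semistable limits of Fano type form an algebraic stack $\frM$ of finite type, and $\frM$ has a proper good moduli space $\overline M$. The points of $\overline M$ correspond bijectively to the isomorphism classes of K-polystable limits of Fano type.
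\end{theorem}

One may take the family to consist of all Fano deformations of a given $(X,L)$. If the class in \eqref{star} is ample on one member, then \eqref{star} holds for all members, by openness of ampleness and semicontinuity. As cscK manifolds are K-polystable \cite{BDL}, the cscK members of the family, up to isomorphism, inject into the compact space $\overline M$.

The heart of Theorem \ref{main} is the next result, which allows singular generic fibres.

\begin{theorem}\label{reduction}
Let $(X,L)$ be a K-semistable variety of Fano type satisfying \eqref{star}, defined over the fraction field of a discrete valuation ring.
\begin{enumerate}[(i)]
\item After a finite extension, $(X,L)$ has a model whose central fibre is K-semistable and of Fano type.
\item A normal model with reduced central fibre is of this kind if and only if it minimises the CM degree among all models over all finite extensions.
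\item The central fibres of any two such models degenerate, by test configurations, to a common K-semistable variety of Fano type.
\end{enumerate}
\end{theorem}

For an example, let $X$ be a del Pezzo surface of degree one, $E\subset X$ a $(-1)$-curve, and $L_\lambda=-K_X+(1-\lambda)E$. Then $\mu(X,L_\lambda)=(2-\lambda)/(2-\lambda^2)$. Since $-2K_X-E$ is again a $(-1)$-curve, $-K_X-yE$ is big exactly when $y<\frac12$. Solving \eqref{star} gives the following.

\begin{corollary}
For each rational $\lambda$ with
$$0.62\approx 1-\tfrac1{\sqrt7}<\lambda<\tfrac13(1+\sqrt7)\approx1.22,$$
the polarised surfaces $(X,L_\lambda)$ have a proper moduli space of K-polystable limits.
\end{corollary}

This interval contains the one, approximately $(0.76,1.16)$, on which \cite{Der} shows that a general such surface has coercive Mabuchi functional.

Theorem \ref{main} should be compared with the compactness results of Chen--Weber \cite{CW} and Zhang--Zhou \cite{ZZ} for non-collapsed cscK surfaces, and with the moduli of K-stable Calabi--Yau fibrations over curves of Hashizume--Hattori \cite{HH}, where properness is not asserted. To our knowledge, it gives the first proper K-moduli spaces, in every dimension, for an open set of polarisations on Fano manifolds. Theorem \ref{reduction}(ii) is a case of Odaka's CM minimisation conjecture, for which see \cite{WX,BX,Hat}. We do not prove that $\overline M$ is projective, and we give $\frM$ its reduced structure.

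We briefly describe the proof. By \eqref{star}, there is a rational $t>\frac{n}{n+1}\mu(X,L)$ and an effective $\Delta$ with $K_X+\Delta\sim_\Q-tL$. K-stability of $(X,L)$ is \emph{not} that of the pair $(X,\Delta)$. However, given any model, we add to $\Delta$ a divisor which is general with respect to that model, and show that the limit provided by Theorem \ref{logfano} has no larger CM degree. This confines the minimisation of the CM degree to a single Hilbert scheme, where it is elementary. Uniqueness of limits is more delicate, since $\Delta$ need not degenerate flatly over a two-dimensional base. We control the resulting error by an extension theorem, and remove it by comparing Hilbert polynomials.

Several ideas are borrowed. Filtering the central fibre by a second model is due to Blum--Xu \cite{BX} and Alper--Blum--Halpern-Leistner--Xu \cite{ABHX}. The proof of Lemma \ref{extension} is an algebraic form of an extremal argument of Berndtsson--P\u aun \cite{BP}. Section \ref{valuations} adapts \cite{BJ,AZ,XZ20,LXZ} to the valuative invariant of Dervan--Legendre \cite{DL}, who suggested that irreducible degenerations should suffice near $-K_X$. Lemma \ref{fixed} is close to the treatment of arcs in \cite{DR,Der26}.

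\

\noindent{\bf Notation and conventions:} We work in characteristic zero, with $n\geq2$. Discrete valuation rings $R$ are essentially of finite type over a field, with uniformiser $\pi$ and fraction field $\K$. Conditions on fibres refer to geometric fibres. A polarisation is an ample $\Q$-Cartier Weil divisor, and we identify numerically equivalent ones. We write $N_k=h^0(X,kL)$, with $k$ sufficiently divisible unless stated otherwise. For a valuation $u$, we write $A_{X,\Delta}(u)$ for its log discrepancy and $S(u)$ for its expected vanishing order with respect to $L$ \cite{BJ}. By the Fujita--Li criterion, a log Fano pair with $-(K_X+B)\sim_\Q sL$ is K-semistable if and only if $A_{X,B}\geq sS$. We do not assume that $K_X$ is $\Q$-Cartier.

\section{Models and the CM degree}

We fix $n$, the degree $L^n$, the slope $\mu$, and a rational number $t$ with $\frac{n}{n+1}\mu<t<\mu$. Set
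$$b=n(\mu-t)>0,\qquad c=t-b=(n+1)t-n\mu>0.$$
The positivity of $c$ is how \eqref{star} enters.

\begin{definition}
A \emph{boundary} on a normal polarised variety $(X,L)$ with these invariants is an effective $\Q$-divisor $\Delta$ with $K_X+\Delta\sim_\Q-tL$. It is \emph{moderate} if $(X,\Delta)$ is klt and $A_{X,\Delta}\geq\frac{3c}4S$. We call $(X,L)$ \emph{admissible} if it has a boundary and $X$ is of Fano type.
\end{definition}

Writing $\Delta=\sum d_jD_j$, we set $b_j=nd_j(D_j.L^{n-1})/L^n$, so that $\sum b_j=b$.

Suppose $\Delta$ is moderate. Let $G_1,\dots,G_l$ be general members of a very ample system $|mL|$, with $l\geq3t$, and put
\begin{equation}\label{Gamma}
\Gamma=\frac{t-c/2}{ml}(G_1+\dots+G_l).
\end{equation}
By Bertini's theorem $(X,\Delta+\sum G_j)$ is lc, so $u(\Gamma)\leq\frac13A_{X,\Delta}(u)$ for all $u$. Hence $(X,\Delta+\Gamma)$ is a K-semistable log Fano pair, with $-(K_X+\Delta+\Gamma)\sim_\Q\frac c2L$.

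A \emph{model} of a polarised variety $(X,L)$ over $\K$ is a flat projective $R$-scheme $\X$ with an ample $\Q$-line bundle $\scL$ extending $(X,L)$. We do not distinguish $\scL$ from its twists by multiples of the central fibre $X_0$. Test configurations are models of the trivial family. If $X_0$ is normal, then $\X$ is regular at the codimension one points of $X_0$. Taking closures and restricting, $L$ and a boundary $\Delta$ then specialise to a Weil divisor $L_0$ and a boundary $\Delta_0$ on $X_0$. We also write $\Delta$ for the closure.

\begin{lemma}\label{bounded}
There is an integer $r=r(n,L^n,c)$ with the following properties.
\begin{enumerate}[(i)]
\item Suppose $(X,B)$ is a K-semistable log Fano pair with $-(K_X+B)\sim_\Q\frac c2L$. Then $rL$ is very ample, its section ring is generated in degree one, and its positive multiples have no higher cohomology. This applies whenever $(X,L)$ has a moderate boundary.
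\item Suppose the central fibre of a model is as in (i), and $(\X,B+X_0)$ is plt for some $B$. Then $r\scL$ is Cartier and very ample.
\end{enumerate}
\end{lemma}

\begin{proof}
Each point of $(X,B)$ has normalised volume at least $\big(\frac{nc}{2(n+1)}\big)^nL^n$ by \cite{Liu}, \cite[Theorem D]{BJ}. The finite degree formula of Xu--Zhuang \cite{XZ21} then bounds the Cartier index of $L$. Part (i) follows from effective base point freeness \cite{Kol93}, Kawamata--Viehweg vanishing and Castelnuovo--Mumford regularity. In (ii), take $\scL$ to be the closure of $L$. The sheaf $\scO(r\scL)$ is Cohen--Macaulay \cite[Corollary 5.25]{KM}, so it restricts to the invertible sheaf $\scO(rL_0)$, and is therefore invertible. Sections extend by (i).
\end{proof}

We say that a model has \emph{exponent $r$} if it is the closure of $X$ in $\pr^{N_r-1}_R$, for some basis of $H^0(X,rL)$.

Two models give lattices $V_k=H^0(\X,k\scL)$ and $V_k'=H^0(\X',k\scL')$ in $H^0(X,kL)$. Their index, which is the length of $V_k'/V_k$ when $V_k\subset V'_k$, is a polynomial
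\begin{equation}\label{expansion}
P(k)=kN_k\Big(E-\frac{M(\X')-M(\X)}{2k}+O(k^{-2})\Big).
\end{equation}
This defines the \emph{CM degree} $M$, up to an additive constant. Over a finite extension of $R$ we divide by the ramification index. For the trivial family we give the trivial model degree zero, so that $M=\DF$ on test configurations. A model is \emph{minimal} if it minimises $M$ among all models over all finite extensions.

After a finite extension and normalisation, the central fibre of any model becomes reduced. This does not increase $M$, and strictly decreases it for a normal model with non-reduced central fibre \cite{LX14,BHJ}.

Compactify the base curve, and the two models in the same way. For a $d$-dimensional subvariety $Y\subset X$, with closures $\Y$ and $\Y'$, set
$$E_Y=\frac{\scL'^{\,d+1}.\Y'-\scL^{d+1}.\Y}{(d+1)L^d.Y}.$$
Thus $E=E_X$, and we define $E_\Delta$ by $bE_\Delta=\sum b_jE_{D_j}$.

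\begin{lemma}\label{formula}
Let $\X,\X'$ be normal models, with $X_0$ integral and $X_0'=\sum X_i'$ reduced. Write $\scL'=\scL+Z$ on a common resolution, with $Z$ vertical. Put $v_i=\ord_{X'_i}$, $z_i=v_i(Z)$ and $m_i=\scL'^n.X_i'/L^n$. Then for any boundary $\Delta$,
$$M(\X')-M(\X)=\sum_im_i\big(A_{\X,\Delta+X_0}(v_i)+tz_i\big)-cE-bE_\Delta.$$
\end{lemma}

\begin{proof}
By Riemann--Roch, for a normal model we have, up to a constant,
$$L^n\cdot M(\X)=K_\X.\scL^n+\tfrac{n\mu}{n+1}\scL^{n+1}=(K_\X+\Delta+t\scL).\scL^n-\tfrac{c}{n+1}\scL^{n+1}-\Delta.\scL^n .$$
Near the central fibre, $K_\X+\Delta+t\scL$ is equivalent to a multiple of $X_0$. Pull back to the resolution and push forward to $\X'$. We find that $K_{\X'}+\Delta+t\scL'$ is the same multiple of $X_0'$, plus $\sum(A_{\X,\Delta+X_0}(v_i)+tz_i)X_i'$. Now intersect with $\scL'^n$ and subtract.
\end{proof}

The next two lemmas concern the geometry of the Hilbert scheme, and do not use \eqref{star}.

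\begin{lemma}\label{minimalss}
Both fibres of a minimal model are K-semistable.
\end{lemma}

\begin{proof}
After a finite extension, any test configuration for either fibre comes from a one-parameter subgroup $\lambda$ which is diagonal in a basis of some $V_m$. For rational $\epsilon\geq0$, let $\X_\epsilon$ be the closure of $\lambda(\pi^\epsilon)X$. For large $k$, the index $P(k)$ of $\X_\epsilon$ has the form $\max_j(\epsilon w_j-\ord p_j)$. Here the $p_j$ are the Pl\"ucker coordinates of the $k$-th Hilbert point of $\X$, and the $w_j$ are their weights. The slope at $\epsilon=0$ is the total weight of the test configuration for $X_0$, and the slope for $\epsilon\gg0$ is that for $X$. Finitely many values of $k$ determine $M$. So the slopes of $M(\X_\epsilon)$ at $0$ and at infinity are the two Donaldson--Futaki invariants, and minimality makes them non-negative.
\end{proof}

Say that a variety embedded by $|rL|$ is \emph{$r$-semistable} if $M\geq0$ on all models of exponent $r$ of the trivial family.

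\begin{lemma}\label{fixed}
\begin{enumerate}[(i)]
\item If $(X,L)$ over $\K$ is $r$-semistable, then $M$ attains a minimum on the models of exponent $r$ over all finite extensions.
\item If the generic fibre of a family over an irreducible variety is $r$-semistable, so are all fibres over a dense open subset.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $G=\GL_{N_r}$. Choose a normal projective flat $R$-scheme $\mathcal G$, containing $G_\K$ as a dense open subset, such that $g\mapsto g\cdot[X]$ extends to a morphism from $\mathcal G$ to the Hilbert scheme. The CM line bundle is $G$-linearised, so its pullback is trivialised over $G_\K$. It is therefore given by a $\Q$-Cartier divisor $D$ supported off $G_\K$. A point $g\in G(\K')$ extends to a multisection of $\mathcal G$. Up to a constant, the CM degree of the corresponding model is the order of $g^*D$ divided by the ramification index.

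A horizontal component of $D$ with negative coefficient would give a model of the trivial family with $M<0$, by taking a curve in the geometric generic fibre through a general point of it. So there is no such component. Let $q$ be the largest number for which $D-q\mathcal G_0$ is effective. Then $M\geq q$. Equality holds for a multisection meeting $G_\K$ and passing through a point of $\mathcal G_0$ outside the support of $D-q\mathcal G_0$. This proves (i).

For (ii), make the same construction over the base of the family. After shrinking the base, $D$ has only horizontal components, so it is effective. Its pullback to any curve meeting $G$ in a fibre is then effective.
\end{proof}

\section{Improving a model}

\begin{proposition}\label{improve}
Suppose $(X,L)$ over $\K$ has a moderate boundary, and let $\X$ be any model. After a finite extension, there is a model $\X'$ of exponent $r$, with admissible central fibre, such that $M(\X')\leq M(\X)$. If $\X$ is normal with reduced central fibre, then equality holds only if $\X=\X'$.
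\end{proposition}

\begin{proof}
We may assume $\X$ is normal with reduced central fibre $\sum X_i$. Take a multiple $m$ of $r$ with $m\scL$ very ample, and $l\geq\max(3t,2n+1)$. Choose $\sigma_1,\dots,\sigma_l\in H^0(\X,m\scL)$ which are general both modulo $\pi$ and on $X$. Then no $\sigma_j$ vanishes on any $X_i$, no $n+1$ of them have a common zero on $\X$, and no $n$ have a common zero on the closure of $\Delta$. Define $\Gamma$ by \eqref{Gamma} with $G_j=\dv\sigma_j$.

By Theorem \ref{logfano}, after a finite extension, $(X,\Delta+\Gamma)$ has a model $(\X',\Delta+\Gamma)$ with K-semistable log Fano central fibre. The pair $(\X',\Delta+\Gamma+X_0')$ is plt by inversion of adjunction, so $\X'$ has exponent $r$ by Lemma \ref{bounded}. We apply Lemma \ref{formula} with $\X'$ as the reference model. Thus $\scL=\scL'+Z$ and $v_i=\ord_{X_i}$, and $E$, $E_\Delta$ are the energies of $\X$ relative to $\X'$.

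We first claim that
\begin{equation}\label{ding}
A_{\X',\Delta+X_0'}(v_i)\geq v_i(\Gamma)+\tfrac c2(E-z_i).
\end{equation}
Measure $v_i$ on sections using $\scL'$, and choose a basis of $V'_k$ which diagonalises the lattice $\{v_i\geq0\}$. Let $B_k$ be the sum of the divisors of its elements, divided by $kN_k$. Since $V_k\subset\{v_i+kz_i\geq0\}$, we have $v_i(B_k)\geq E-z_i-o(1)$. The restriction of $B_k$ to $X_0'$ is of basis type. For $\lambda<1$ and $k\gg0$, K-semistability of the central fibre \cite{BJ} and inversion of adjunction show that $(\X',\Delta+\Gamma+\lambda\frac c2B_k+X_0')$ is lc. Letting $k\to\infty$ and $\lambda\to1$ gives \eqref{ding}.

Write $\sigma_j=\pi^{e_j}\sigma_j'$ with $\sigma'_j\in V'_m\setminus\pi V'_m$, and let $e=\frac1{ml}\sum e_j$. As $\sigma_j$ does not vanish on $X_i$, we have $v_i(\sigma'_j)+e_j+mz_i=0$. Hence $v_i(\Gamma)=-(t-\frac c2)(z_i+e)$. Substituting this and \eqref{ding} in Lemma \ref{formula}, the $z_i$ cancel and we obtain
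\begin{equation}\label{gain}
M(\X)-M(\X')\geq\tfrac c2(-e-E)+b(-e-E_\Delta).
\end{equation}

To see that both terms are non-negative, let $Y$ be $X$ or a component of $\Delta$, and let $d=\dim Y$. The resultant (Chow form) of $Y$ is a polynomial in $d+1$ elements of $H^0(X,mL)$, of degree $m^dL^d.Y$ in each. Each model scales it to be primitive on its lattice, and it is then a unit exactly at the tuples with no common zero on the closure of $Y$. The two scalings differ by the power of $\pi$ given by the difference of the numbers $(m\scL)^{d+1}.\Y$ for the two models; see \cite{Zha}. For a set $J$ of $d+1$ indices, the resultant for $\X$ is a unit at $(\sigma_j)_{j\in J}$, and the resultant for $\X'$ is integral at $(\sigma'_j)_{j\in J}$. Therefore
$$E_Y\leq-\frac1{m(d+1)}\sum_{j\in J}e_j,$$
with equality only if these $\sigma_j'$ have no common zero on the closure of $Y$ in $\X'$. Averaging over $J$ gives $E_Y\leq-e$, so $M(\X')\leq M(\X)$.

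Suppose equality holds. Then no $n+1$ of the $\sigma_j'$ have a common zero on $\X'$. For every divisorial valuation $v$ with $v(\pi)=1$ and every $J$ of size $n+1$, we thus have
$$\min_{j\in J}v(\sigma'_j)=0,\qquad\min_{j\in J}\big(v(\sigma_j')+e_j\big)=-mv(Z).$$
Taking $v=\ord_{X_0'}$ shows that $\min_Je_j$ does not depend on $J$. As $l\geq2n+1$, there is a $J$ on which $e_j$ is constant. Using this $J$, we see that $v(Z)$ does not depend on $v$. So $Z$ is a multiple of the central fibre and $\X=\X'$.
\end{proof}

Together with Lemma \ref{minimalss}, this gives the following.

\begin{corollary}\label{minimalgood}
If $(X,L)$ has a moderate boundary, then every minimal normal model with reduced central fibre has exponent $r$, and its central fibre is admissible and K-semistable.
\end{corollary}

\section{Valuations on K-semistable varieties}\label{valuations}

In this section $(X,L)$ is admissible and K-semistable, over an algebraically closed field, and $\Delta=\sum d_jD_j$ is \emph{any} boundary.

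Filtrations of the section ring are multiplicative and linearly bounded. We write $F(\sigma)$ for the order of a section, and $\wt$ for the sum of the jumping numbers on a subquotient, with its induced filtration. We set $S(F)=\lim\wt(H^0(X,kL))/kN_k$. A valuation $u$ and $a\in\R$ give a filtration $u+a$, with $\sigma\mapsto u(\sigma)+ka$ in degree $k$. Let $S_j(u)$ be the $S$-invariant of the quotient filtration induced by $u$ on the section ring of $(D_j,L)$, and put
$$\hat S(u)=cS(u)+\sum b_jS_j(u).$$

A \emph{mixed basis divisor} of level $k$ is a divisor $\Theta=cB+\sum b_jB_j\sim_\Q tL$ of the following kind. The divisor $B$ is the average of $\frac1k\dv\sigma$ over a basis of $H^0(X,kL)$. The divisor $B_j$ is the same average over a set of sections on $X$ which restricts to a basis of $H^0(D_j,kL)$. For a fixed $u$ of finite log discrepancy, choosing compatible bases and lifts gives $\Theta_k$ with $u(\Theta_k)\to\hat S(u)$. In the other direction, for each $\epsilon>0$ and $k\gg0$,
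\begin{equation}\label{uniform}
u(\Theta)\leq(1+\epsilon)\hat S(u)\quad\text{for all such $u$ and all $\Theta$ of level $k$.}
\end{equation}
This is \cite[Corollary 2.10]{BJ}, applied to $X$ and to each $D_j$. Its proof uses only Okounkov bodies, so it does not need $D_j$ to be normal.

\begin{proposition}\label{valuative}
For $\lambda<1$ and $k\gg0$, the pair $(X,\Delta+\lambda\Theta)$ is klt for every mixed basis divisor of level $k$. Consequently $A_{X,\Delta}(u)\geq\hat S(u)$ for all $u$ of finite log discrepancy, and $\Delta$ is moderate.
\end{proposition}

\begin{proof}
Take $k$ so large that \eqref{uniform} holds with $\lambda(1+\epsilon)<1$, and suppose the pair is not klt. Choose a klt log Fano pair $(X,\Delta_1)$. For some $s\in(0,1]$, the pair
$$\big(X,(1-s)\Delta_1+s(\Delta+\lambda\Theta)\big)$$
is lc but not klt, and its anti-log canonical class is ample. A divisorial lc place $u$ satisfies $A_{X,\Delta}(u)\leq\lambda u(\Theta)<\hat S(u)$.

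Decreasing $s$ slightly gives a klt log Fano pair for which $u$ has log discrepancy less than one. By \cite{BCHM}, $u$ can be extracted on a variety of Fano type, so its filtration is finitely generated. It defines a test configuration with integral central fibre, for which $E=S(u)$ and $E_{D_j}=S_j(u)$. Lemma \ref{formula} gives $\DF=A_{X,\Delta}(u)-\hat S(u)<0$, a contradiction. The inequality for general $u$ follows by taking $\Theta_k$ compatible with $u$.
\end{proof}

Let $F$ be a filtration with $F\geq0$. If $\Theta=\sum a_i\dv\sigma_i$ with $a_i\in\Q_{>0}$, write $F(\Theta)=\sum a_iF(\sigma_i)$. Define
$$\ell(F)=\sup\{F(\Theta):\ \Theta\sim_\Q t'L\text{ for some }0\leq t'<t,\ (X,\Delta+\Theta)\text{ klt}\}.$$
The following is a form of an argument in \cite{XZ20}.

\begin{lemma}\label{dominate}
There are a quasi-monomial valuation $u$, possibly trivial, and $a\in\R$, such that $F\leq u+a$ and $A_{X,\Delta}(u)+ta\leq\ell(F)$.
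\end{lemma}

\begin{proof}
Let $T$ be the supremum of $F(\sigma)/k$ over non-zero sections. For $\tau<T$, let $I^\tau_\bullet$ be the graded sequence of base ideals of the systems $\{F\geq\tau k\}\subset H^0(X,kL)$. Put
$$\tau_0=\sup\{\tau<T:\lct(X,\Delta;I^\tau_\bullet)>t\}.$$
Averaging general members of these systems shows $\ell(F)\geq t\tau_0$. If $\tau_0=T$, take $u$ trivial and $a=T$.

Suppose $\tau_0<T$. For any $u$, the function $f(\tau)=u(I_\bullet^\tau)$ is convex and vanishes for $\tau\leq0$. So $1/\lct(X,\Delta;I^\tau_\bullet)$ is convex, hence continuous, and $\lct(X,\Delta;I^{\tau_0}_\bullet)=t$. By Xu's theorem \cite{Xu20}, a quasi-monomial valuation $u$ computes this threshold, so that $A_{X,\Delta}(u)=tf(\tau_0)>0$. Rescale $u$ so that $1$ is a subgradient of $f$ at $\tau_0$, and put $a=\tau_0-f(\tau_0)$. Then $f(\tau)\geq\tau-a$ for all $\tau<T$, which says that $F\leq u+a$. Moreover $A_{X,\Delta}(u)+ta=t\tau_0$.
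\end{proof}

We will need to compute $\sum b_jS_j$ on a non-reduced scheme.

\begin{lemma}\label{thick}
Let $H=p\Delta$ be integral and $u$ quasi-monomial. With the filtration induced by $u$,
$$\limsup_{k\to\infty}\frac{\wt\big(H^0(X,kL)/H^0(X,kL-H)\big)}{pN_k}\leq\sum b_jS_j(u).$$
\end{lemma}

\begin{proof}
Add the components of $H$ one at a time. Weights are additive, so it suffices to bound those of $Q_k=H^0(kL-H')/H^0(kL-H'-D_j)$, where $0\leq H'\leq H$. Fix a rational section $\gamma$ of some $k_1L$ such that $\dv\gamma+H'$ is effective and does not contain $D_j$. Multiplication by $\gamma$ embeds $Q_k$ in $H^0(D_j,(k+k_1)L)$, lowering orders by at most $|u(\gamma)|$. All orders are non-negative, so
$$\wt Q_k\leq\wt H^0(D_j,(k+k_1)L)+O(k^{n-1})=\big(b_jS_j(u)/d_j+o(1)\big)N_k.$$
There are $pd_j$ such terms for each $j$.
\end{proof}

A \emph{$\Q$-complement} of a pair $(X,B)$ is an effective $\Gamma\sim_\Q-(K_X+B)$ with $(X,B+\Gamma)$ lc. We use two results of Liu--Xu--Zhuang.
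\begin{enumerate}[(a)]
\item \cite[Lemma 3.2]{LXZ} Let $Z$ be $\Q$-factorial and of Fano type. There is an $\epsilon_0>0$, depending only on $\dim Z$ and the coefficients of $B$ and $C$, such that if $(Z,B+(1-\epsilon_0)C)$ has a $\Q$-complement, so does $(Z,B+C)$.
\item \cite[Theorem 4.2]{LXZ} Let $(Y,C)$ be a log smooth model of a log Fano pair $(X,\Delta)$, and let $u$ be monomial on $(Y,C)$. Suppose $u$ is an lc place of a $\Q$-complement whose strict transform contains an ample $\Q$-divisor not containing any stratum of $C$. Then the graded ring $\gr_u$ is finitely generated, and the induced degeneration is a klt log Fano pair.
\end{enumerate}

\begin{proposition}\label{fg}
Let $u$ be quasi-monomial with $A_{X,\Delta}(u)=\hat S(u)$. Then the graded ring $\gr_u$ of the section ring of $L$ is finitely generated, and $\Proj\gr_u$ is of Fano type.
\end{proposition}

\begin{proof}
We follow \cite[Section 3]{LXZ}, and may assume $u$ is non-trivial. Write $u=u_\xi$ as a monomial valuation on a log smooth model $\rho\colon(Y,C)\to(X,\Delta)$, where the entries of $\xi$ are linearly independent over $\Q$. Choose an effective $G\sim_\Q L$ containing a positive multiple of the pushforward of a general ample divisor on $Y$. Put $B_0=\Delta+\frac{c}{2(n+2)}G$. By (b), it is enough to show that $u$ is an lc place of a $\Q$-complement of $(X,B_0)$.

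Choose $\Theta_k$ compatible with $u$, and such that the basis defining $B$ is also compatible with the filtration by order of vanishing along $G$ \cite[Lemma 3.1]{AZ}. The multiple of $G$ contained in $B$ tends to $\frac1{n+1}$. Take $\lambda_k\to1$ slowly, so that Proposition \ref{valuative} applies, and add a general divisor to $\Delta+\lambda_k\Theta_k$. We obtain klt $\Q$-complements $\Gamma_k$ of $(X,B_0)$ with $A_{X,B_0+\Gamma_k}(u)\to0$.

The functions $f_k(\zeta)=A_{X,B_0+\Gamma_k}(u_\zeta)$ are convex and homogeneous, and $0\leq f_k(\zeta)\leq A_{X,\Delta}(u_\zeta)$. So they have a common Lipschitz constant $C_0$ near the ray through $\xi$. By Kronecker's theorem, for small $\epsilon>0$ there are integral vectors $\zeta_i$, generating a cone which contains $\xi$, and reals $q_i\geq1$, with $|\zeta_i-q_i\xi|<\epsilon$. For $k\gg0$,
$$f_k(\zeta_i)\leq q_if_k(\xi)+C_0\epsilon<2C_0\epsilon.$$
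Let $C_i$ be the prime divisor corresponding to $u_{\zeta_i}$. Its log discrepancy is also less than $2C_0\epsilon$. By \cite{BCHM}, there is a $\Q$-factorial variety $Z\to X$ of Fano type which extracts exactly the exceptional $C_i$.

Let $B_Z$ be the strict transform of $B_0$ with the $C_i$ removed. The crepant pullback of $B_0+\Gamma_k$ contains $B_Z+(1-2C_0\epsilon)\sum C_i$. For $\epsilon$ small, (a) gives a $\Q$-complement of $(Z,B_Z+\sum C_i)$. Pushing forward, we obtain a $\Q$-complement of $(X,B_0)$ for which every $u_{\zeta_i}$ is an lc place. By convexity, so is $u$.
\end{proof}

\section{K-semistable fibres minimise the CM degree}

In this section $\X$ is a model whose generic fibre has a boundary $\Delta$, and whose central fibre $X_0$ is admissible and K-semistable. By Proposition \ref{valuative} and inversion of adjunction, $(\X,\Delta+X_0)$ is plt, so $\X$ has exponent $r$. The stability threshold is lower semicontinuous \cite{BL}, so $\Delta$ is moderate on the generic fibre.

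We compare $\X$ with a \emph{competitor}, which is one of the following.
\begin{enumerate}
\item[(V)] Another normal model $\X'$ with integral central fibre.
\item[(H)] A normal test configuration for the generic fibre, with integral central fibre.
\end{enumerate}
The central fibre of the competitor defines a $\Z$-valued valuation $w$ on $\X$, with $w(\pi)=1$ in case (V) and $w(\pi)=0$ in case (H). Write $M(w)$ for $M(\X')-M(\X)$ or for the Donaldson--Futaki invariant respectively. We discard the trivial competitors, for which there is nothing to prove, so that $w$ is a multiple of $\ord_W$ for a divisor $W\neq X_0$ over $\X$. We twist the polarisation of the competitor so that $z=0$ in Lemma \ref{formula}.

Let $H=p\Delta$ be integral, and let $U_k\subset V_k$ be the submodule of sections vanishing on $H$. Write $\bar U_k\subset\bar V_k=H^0(X_0,kL_0)$ for the reductions modulo $\pi$. For $\bar\sigma\in\bar V_k$, let $F(\bar\sigma)$ be the largest value of $w$ on a lift to $V_k$. For $\bar\sigma\in\bar U_k$, let $F^U(\bar\sigma)$ be the largest value of $w$ on a lift to $U_k$. Then $F$ is a filtration of the section ring of $X_0$.

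Diagonalising $w$ on $V_k$ shows that $\wt(F)$ is the polynomial $P(k)$ of the competitor. In the same way, $\wt(F)-\wt(F^U)$ is the corresponding index or weight for the subscheme $H$, whose leading term is $pbE_\Delta N_k$. With $A(w)=A_{\X,\Delta+X_0}(w)$, Lemma \ref{formula} becomes
\begin{equation}\label{Mw}
M(w)=A(w)-cS(F)-\lim_{k\to\infty}\frac{\wt(F)-\wt(F^U)}{pN_k}.
\end{equation}
The filtration $F^U$ may be smaller than the restriction of $F$. The following extension result bounds the difference.

\begin{lemma}\label{extension}
Let $\Theta\sim_\Q t'\scL$ be effective, with $t'<t$ and $(\X,\Delta+\Theta+X_0)$ plt. Put $\kappa=A(w)-w(\Theta)$. Then $F^U\geq F-p\kappa$ on $\bar U_k$.
\end{lemma}

\begin{proof}
Let $0\neq\bar\sigma\in\bar U_k$, and choose lifts $\sigma\in V_k$ and $\sigma'\in U_k$ with $w(\sigma)=F(\bar\sigma)$ and $w(\sigma')=F^U(\bar\sigma)$. Set
$$B=\Delta+\Theta+\tfrac1p\dv\sigma+\big(1-\tfrac1p\big)\dv\sigma'.$$
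Then $k\scL-(K_\X+B+X_0)\sim_\Q(t-t')\scL$ is ample. Take a log resolution $\rho\colon\Y\to\X$ on which $W$ appears, let $Y_0$ be the strict transform of $X_0$, and write
$$K_\Y+Y_0+B_\Y=\rho^*(K_\X+B+X_0).$$
Put $\mathcal N=\rho^*k\scL-\lfloor B_\Y\rfloor$. Kawamata--Viehweg vanishing gives $H^1(\Y,\mathcal N-Y_0)=0$.

Both $\sigma$ and $\sigma'$ restrict to $\bar\sigma$, and $(X_0,\Delta_0+\Theta_0)$ is klt. Hence $\lfloor B_\Y\rfloor|_{Y_0}\leq\rho^*\dv\bar\sigma$, so that $\bar\sigma$ is a section of $\mathcal N|_{Y_0}$. It extends to a section of $\mathcal N$, which gives a lift $\sigma''\in V_k$ of $\bar\sigma$.

Along $D_j$, the coefficient of $B$ is at least $d_j+(1-\frac1p)pd_j=pd_j$, which is an integer. So $\sigma''\in U_k$. Along $W$, we obtain
$$w(\sigma'')>-A_{\X,B+X_0}(w)=-\kappa+\tfrac1pw(\sigma)+\big(1-\tfrac1p\big)w(\sigma').$$
By the choice of $\sigma'$ we have $w(\sigma')\geq w(\sigma'')$. Rearranging gives $w(\sigma')>w(\sigma)-p\kappa$.
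\end{proof}

\begin{proposition}\label{inequality}
We have $M(w)\geq0$. If $M(w)=0$, there are a quasi-monomial valuation $u$ on the geometric central fibre and $a\in\R$ with
$$F\leq u+a,\qquad S(F)=S(u)+a,\qquad A_{X_0,\Delta_0}(u)=\hat S(u).$$
\end{proposition}

\begin{proof}
Take $u$ and $a$ from Lemma \ref{dominate}. The divisors $\Theta_0$ used in its proof are averages of general members of linear systems defined over the residue field of $R$. They lift to divisors $\Theta$ on $\X$ with $w(\Theta)=F(\Theta_0)$, and $(\X,\Delta+\Theta+X_0)$ is plt by inversion of adjunction. Thus for any $\epsilon>0$, Lemma \ref{extension} applies with
$$0\leq\kappa\leq A(w)-A_{X_0,\Delta_0}(u)-ta+\epsilon.$$
It gives
$$\wt(F)-\wt(F^U)\leq\wt(\bar V_k/\bar U_k)+p\kappa N_k,$$
where the quotient is filtered by $F$.

The space $\bar U_k$ lies in $H^0(X_0,kL_0-p\Delta_0)$. Both have codimension $(pb+o(1))N_k/k$ in $\bar V_k$, so replacing one by the other changes weights by $o(N_k)$. Since $F\leq u+a$, Lemma \ref{thick} gives
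$$\wt(\bar V_k/\bar U_k)\leq\Big(\sum b_jS_j(u)+ba+o(1)\Big)pN_k,$$
where the sum is over the components of $\Delta_0$. Substitute in \eqref{Mw} and let $\epsilon\to0$. As $t-b=c$, we obtain
$$M(w)\geq\big(A_{X_0,\Delta_0}(u)-\hat S(u)\big)+c\big(S(u)+a-S(F)\big).$$
The first term is non-negative by Proposition \ref{valuative}, and the second because $F\leq u+a$.
\end{proof}

By Proposition \ref{improve}, it suffices to compare $\X$ with competitors of type (V) over finite extensions. With Lemma \ref{minimalss}, this proves the following.

\begin{corollary}\label{ssminimal}
The model $\X$ is minimal, and its generic fibre is admissible and K-semistable.
\end{corollary}

We now turn to the case of equality, for which we need a simple fact about graded rings.

\begin{lemma}\label{maximal}
Let $B$ be the section ring of a normal $n$-dimensional polarised variety. Let $A'\subset B$ be a graded subring with $\dim B_k/A'_k=o(k^n)$. Suppose $C$ is a graded ring between $A'$ and its graded fraction field, with $\dim C_k=\dim B_k$. Then $C=B$.
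\end{lemma}

\begin{proof}
Counting dimensions shows that $A'$ and $B$ have the same graded fraction field. Suppose $\gamma\in C_m$ is not in $B$. Then $\gamma$ has a pole along some prime divisor $D$. For $k=2mj$, the space $C_k$ contains $A'_k+\gamma^jA'_{mj}$. An element $\gamma^j\tau$ of the intersection of these two spaces has $\ord_D\tau\geq j$. Subtracting $D$ from an ample class strictly decreases its volume \cite{FKL}. So the intersection has dimension at most $(1-\epsilon)\dim B_{mj}$, for some $\epsilon>0$ and all large $j$. Therefore
$$\dim C_k\geq\dim B_k+\epsilon\dim B_{mj}-o(k^n),$$
a contradiction. Thus $C\subset B$, and the dimensions agree.
\end{proof}

\begin{proposition}\label{equality}
Suppose the central fibre of the competitor is also admissible and K-semistable. Then $\bigoplus_{r|k}\gr_F\bar V_k$ is the section ring of $(Y,rL_Y)$, for an admissible K-semistable variety $(Y,L_Y)$.
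\end{proposition}

\begin{proof}
In case (V), Proposition \ref{inequality} applies in both directions, so $M(w)=0$. In case (H), the Futaki invariant of a K-semistable variety vanishes, so again $M(w)=0$. Let $F_*=u+a$ be given by Proposition \ref{inequality}. We extend the residue field to its algebraic closure, and prove that $F=F_*$. Until the last step, we work in sufficiently divisible degrees.

\emph{Step 1: $F_*$ is a test configuration.} By Proposition \ref{fg}, $B=\gr_{F_*}$ is finitely generated, and is the section ring of a normal variety $Y$. Nearby divisorial valuations have the same graded ring \cite[Lemma 2.10]{LX18}, and the weights are linear in the valuation. So the total weight $P_*(k)$ of $F_*$ is a polynomial, whose coefficient $M_*$ in \eqref{expansion} is a limit of Donaldson--Futaki invariants of $X_0$. In particular $M_*\geq0$.

We have $P\leq P_*$, and the leading terms agree. Comparing the next terms gives $M_*\leq M(w)=0$. Hence $M_*=0$ and
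\begin{equation}\label{deficit}
0\leq P_*(k)-P(k)=O(k^{n-1}).
\end{equation}
Choose a basis compatible with both $F$ and $F_*$. Since $F$ is $\Z$-valued, the fractional parts of the jumps of $F_*$ have sum $O(k^{n-1})$. So for any $\delta>0$, all but $O(k^{n-1})$ of them are less than $\delta$. Multiplication by a homogeneous element of the domain $B$ shifts all jumps by its weight, so every such weight must be an integer.

Thus $F_*$ is a normal test configuration with integral central fibre $Y$ and $\DF=0$. By Corollary \ref{ssminimal} for the trivial family, it is minimal. By Corollary \ref{minimalgood}, it has exponent $r$, and $Y$ is admissible and K-semistable.

Put $A=\gr_F$. By \eqref{deficit}, the natural map of bigraded rings $A\to B$ has kernel $\frp$ and cokernel of dimension $O(k^{n-1})$ in degree $k$. Let $A'=A/\frp\subset B$.

\emph{Step 2: $P=P_*$ in case (V).} Exchanging the two models gives filtrations $F'\leq F'_*$ on $X_0'$, with total weights $P'\leq P'_*$. There is a constant $T$ such that multiplication by $\pi^{-\lambda}$ identifies $\gr_F^\lambda$ with $\gr_{F'}^{kT-\lambda}$ in degree $k$. Indeed, both are the quotient of $V_k\cap\pi^\lambda V_k'$ by
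$$(\pi V_k\cap\pi^\lambda V'_k)+(V_k\cap\pi^{\lambda+1}V'_k).$$
Hence $\gr_{F'}=A$ and $P(k)+P'(k)=kTN_k$.

Let $\frp'$ be the kernel of $A\to B'=\gr_{F'_*}$. If $\sigma\in\frp\setminus\frp'$ is homogeneous, then $\sigma A\subset\frp$ has dimension of order $k^n$, which is impossible. By symmetry $\frp=\frp'$. Lemma \ref{maximal} now gives $B=B'$, compatibly with the bigradings. So also $P_*(k)+P_*'(k)=kTN_k$, which forces $P=P_*$.

\emph{Step 3: $P=P_*$ in case (H).} Replace $R$ by a complete unramified extension with algebraically closed residue field. Let $\scA=\bigoplus\gr_wV_k$. This is a bigraded domain, free over $R$, with $\scA/\pi\scA=A$. Let $\scA_{(\frp)}$ be obtained by inverting the homogeneous elements whose reduction is not in $\frp$.

Every homogeneous $\sigma\in\frp$ is annihilated by a homogeneous element outside $\frp$, since otherwise $\sigma A$ would surject onto $A'$. So $\scA_{(\frp)}/\pi\scA_{(\frp)}$ is the bigraded fraction field of $A'$. Next consider the ideal
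$$I=\scA_\K\cap\bigcap_j\pi^j\scA_{(\frp)}$$
of $\scA_\K$. Elements of $\scA$ with independent images in $A'$ are independent modulo $I$, so $\dim I_k=O(k^{n-1})$. As $\scA_\K$ is a domain, $I=0$.

Since $R$ is complete, it follows that each bigraded piece of $\hat\scA=\scA_\K\cap\scA_{(\frp)}$ is a lattice. The ring $C=\hat\scA/\pi\hat\scA$ therefore has the same bigraded dimensions as $A$, and lies between $A'$ and its fraction field. Lemma \ref{maximal} gives $C=B$, and so $P=P_*$.

\emph{Step 4.} The model $\X$, the competitor and the test configuration of Step 1 all have exponent $r$, with vanishing higher cohomology. So $P$ and $P_*$ are polynomials for all $k$ divisible by $r$, and they agree for all such $k$. Since $F\leq F_*$, we conclude that $F=F_*$ in these degrees.
\end{proof}

\section{The moduli space}

\begin{proof}[Proof of Theorem \ref{reduction}]
By \eqref{star}, we may choose $t$ so that $(X,L)$ is admissible. Averaging conjugates, we may take the boundary to be defined over $\K$. It is moderate by Proposition \ref{valuative}. Corollary \ref{ssminimal}, applied to the trivial family, shows that $(X,L)$ is $r$-semistable.

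By Lemma \ref{fixed}, some model minimises $M$ among those of exponent $r$. By Proposition \ref{improve} it is minimal, and it may be replaced by a minimal model with admissible central fibre. This fibre is K-semistable by Lemma \ref{minimalss}, proving (i).

Part (ii) is Corollary \ref{minimalgood} together with Corollary \ref{ssminimal}. For (iii), the filtrations $F$ and $F'$ of the two central fibres have the same graded ring, and Proposition \ref{equality} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For fixed $t$ and $p$, the existence of a section of $p(-K_X-tL)$ is a closed condition on the base. As $\C$ is uncountable and the base is irreducible, a single $t$ works for all members. Replace $r$ by a multiple, so that $rL$ is very ample on all members.

Let $Z$ be the closure, with its reduced structure, of the locus in the Hilbert scheme of $\pr^{N_r-1}$ parametrising members embedded by $|rL|$. It is irreducible and $\GL_{N_r}$-invariant. Every normal fibre over $Z$ is a specialisation of the generic one. So it carries a Weil divisor $L$ with $rL\sim\scO(1)$, and a boundary.

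Let $Z^{ss}\subset Z$ be the set of points whose fibre is K-semistable, of Fano type, and embedded by the complete linear system. By Proposition \ref{valuative} and Lemma \ref{bounded}, every K-semistable limit of Fano type occurs in $Z^{ss}$.

\emph{Openness.} Normality and non-degeneracy are open conditions, so Corollary \ref{ssminimal} shows that $Z^{ss}$ is stable under generisation. Let $Y\subset Z$ be an irreducible closed subset meeting $Z^{ss}$. Its generic point then lies in $Z^{ss}$, and it suffices to show that $Z^{ss}$ contains a dense open subset of $Y$.

After shrinking $Y$, a boundary of the generic fibre extends to a family of log Fano pairs. On the generic fibre we have $A\geq cS$, so by \cite{BL} we may assume all these boundaries are moderate. The generic fibre is $r$-semistable by Corollary \ref{ssminimal}. By Lemma \ref{fixed}(ii), we may assume all fibres are $r$-semistable. Proposition \ref{improve} then gives $\DF\geq0$ for every test configuration of every fibre. Thus $Z^{ss}$ is open, and
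$$\frM=[Z^{ss}/\GL_{N_r}]$$
is an algebraic stack of finite type with affine diagonal.

\emph{Existence of $\overline M$.} By Alper--Halpern-Leistner--Heinloth \cite[Theorem A]{AHH}, such a stack has a separated good moduli space if it is S-complete and $\Theta$-reductive. It is enough to test discrete valuation rings essentially of finite type; see also \cite{ABHX}. The two conditions ask that maps to $\frM$ extend over the closed point of
$$\big[\Spec\big(R[x,y]/(xy-\pi)\big)/\mathbb G_m\big]\quad\text{and}\quad\big[\Spec R[y]/\mathbb G_m\big]$$
respectively. A map from the complement of that point is a model $\X$ together with a competitor, of type (V) or (H) respectively, both with central fibre in $Z^{ss}$.

In each case form the Rees algebra
$$\bigoplus_{r|k}\bigoplus_{\lambda\in\Z}\{\sigma\in V_k:w(\sigma)\geq\lambda\}\,y^{-\lambda}.$$
Diagonalising $w$ shows that each piece of fixed degree $k$ is free over $R[x,y]/(xy-\pi)$ or $R[y]$. The fibre at the closed point is $\gr_F$. By Proposition \ref{equality} and Lemma \ref{bounded}, this fibre is generated in degree $r$, so the Rees algebra is too. Its $\Proj$ is therefore a flat family in $\pr^{N_r-1}$ extending the given one, whose new fibre is admissible and K-semistable. As $Z$ is closed and the base is reduced, the family defines a map to $\frM$. So $\frM$ has a separated good moduli space $\overline M$.

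\emph{Properness.} By \cite[Theorem A]{AHH}, $\overline M$ is proper if $\frM$ satisfies the existence part of the valuative criterion. This is Theorem \ref{reduction}(i), since the model produced there has exponent $r$.

\emph{Points.} The points of $\overline M$ are the closed points of $\frM$. Every point of $\frM$ degenerates to a closed point by a test configuration \cite{AHH}. This test configuration has $\DF=0$, since its central fibre is K-semistable. So K-polystable varieties give closed points.

Conversely, let $(X,L)$ be a closed point, and take a normal test configuration with $\DF=0$. It is minimal by Corollary \ref{ssminimal}, so its central fibre is reduced. By Corollary \ref{minimalgood}, it defines a map $[\mathbb A^1/\mathbb G_m]\to\frM$. As the point is closed, this map factors through the classifying stack of its stabiliser, so the test configuration is a product. Hence $(X,L)$ is K-polystable.
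\end{proof}

\end{document}
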